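# Structure-Adaptive Estimation of Expanding Maps from a Noisy Orbit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a smooth expanding map of the torus from one trajectory observed in Gaussian noise of fixed variance $\sigma^2$. Viewed as regression with errors in variables, this problem suggests a logarithmic rate of convergence. We show that the minimax risk is polynomial at every noise level: it equals $n^{-\Theta(1/(1+\sigma^2))}$. As $\sigma\to0$, the exponent tends to $\beta/(2\beta+d)$, which is the exponent of $\beta$-smooth regression in dimension $d$ with exactly observed covariates. The upper bound is attained in polynomial time by structural adaptation. The localizing weights are products of low-degree trigonometric polynomials along the orbit, and each round uses the current estimate of the map to reposition their zeros.

## 1 Introduction

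This paper asks how accurately the law of motion of a chaotic system can be recovered from one noisy trajectory. The question is basic to nonlinear time series analysis, since forecasts, invariant densities and Lyapunov exponents are all computed from that law. Without noise, the map can be estimated by local methods (Bosq and Guégan, 1995; Adams and Nobel, 2001). With measurement noise, practitioners alternate between fitting the dynamics and correcting the trajectory (Kostelich and Yorke, 1988; Hammel, 1990), but these schemes come without risk bounds. Lalley (1999) and Lalley and Nobel (2006) proved that a hyperbolic orbit can be recovered when the noise is bounded and small, and that in general it cannot be recovered when the noise is Gaussian. The system itself may still be learnable. McGoff, Mukherjee, Nobel and Pillai (2015) proved consistency of maximum likelihood for certain chaotic families, and Steinwart and Anghel (2009) proved consistency of forecasts. These results give no rate for the map; see also the survey of McGoff, Mukherjee and Pillai (2015).

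The standard route to a rate is deconvolution, and for Gaussian errors it is very slow. In regression with errors in variables, the optimal rate for a $\beta$-smooth function is $(\log n)^{-\beta/2}$ (Fan and Truong, 1993). Bounds for noisy autoregression are logarithmic too (Comte, Lacour and Rozenholc, 2010). The same happens if the graph of the map is treated as a manifold (Genovese et al., 2012) or as the support of a distribution (Capitao-Miniconi, Gassiat and Lehéricy, 2023). To our knowledge, it has been open whether a nonparametric class of chaotic maps can be learned at any polynomial rate under Gaussian observation noise.

We answer this question for uniformly expanding maps of the torus $\mathbb T=\mathbb R^d/\mathbb Z^d$. The observations $Y_0,\dots,Y_n$ follow the model

$$
X_{t+1}=T(X_t),\qquad Y_t=X_t+\sigma Z_t \pmod{\mathbb Z^d}, \tag{1}
$$

where $T$ is unknown and the $Z_t$ are independent standard Gaussian vectors. The noise level $\sigma$ does not decrease with $n$.

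Our method rests on *structural adaptation*. Hristache et al. (2001) introduced this idea for dimension reduction, and Puchkin and Spokoiny (2019) brought it to manifold estimation. In their work, large noise spoils the usual localizing weights, and good weights depend on the unknown tangent spaces. They therefore alternate between estimating that structure and rebuilding the weights with a smaller bandwidth. Here the role of the tangent spaces is played by the preimage sets $T^{-1}(z)$. Once these are known approximately, a window of $O(\log(1/h))$ consecutive observations locates a state to within $h$, and only a bounded number of frequencies of each observation has to be deconvolved. The cost of deconvolution is then polynomial in $1/h$. A local polynomial fit with these weights improves the estimate of $T$, and with it the preimage sets.

We call the procedure the structure-adaptive dynamics estimator (SADE). For every $\delta>0$ there is a constant $A$ such that, for all $\sigma$ and large $n$, it satisfies with high probability

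$$
\|\widehat T-T\|_\infty\le n^{-\beta/(2\beta+d+\delta+A\sigma^2)}. \tag{Theorem 1}
$$

Conversely, the minimax risk $R_n(\sigma)$ obeys

$$
R_n(\sigma)\gtrsim\Big(\frac{\sigma^2\log n}{n}\Big)^{\beta/(2\beta+d)},\qquad R_n(\sigma)\ge n^{-4\beta/\sigma^2}\ \text{ if }\sigma\ge1. \tag{Theorem 2}
$$

These bounds determine the minimax exponent up to a constant factor for all $\sigma$, and exactly in the limit $\sigma\to0$. We do not find its exact value at a fixed $\sigma$, and we do not treat invertible hyperbolic systems.

Section 2 lists the assumptions, Section 3 builds the estimator, and Section 4 states the results. Section 5 proves them, with the proofs of most lemmas placed in the appendices.

## 2 Model Assumptions

We write $|x-x'|$ for the flat distance on $\mathbb T$ and $\|T-T'\|_\infty=\sup_x|T(x)-T'(x)|$. Fix an integer $\beta\ge2$ and numbers $1<\lambda<L$. First, the map is smooth and expanding:

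$$
T\in\mathcal T=\big\{T\in C^\beta(\mathbb T,\mathbb T):\ |DT(x)v|\ge\lambda|v|\ \text{for all }x,v,\ \ \|D^jT\|_\infty\le L\ \text{for }1\le j\le\beta\big\}. \tag{A1}
$$

Second, the initial state is random, which rules out uninformative orbits such as periodic ones:

$$
X_0\text{ has a Lebesgue density bounded by }L. \tag{A2}
$$

This density need not be known. Third,

$$
Z_0,Z_1,\dots\text{ are i.i.d. }\mathcal N(0,I_d),\text{ independent of }X_0,\text{ and }\sigma>0\text{ is known}. \tag{A3}
$$

Put $R_n(\sigma)=\inf_{\widehat T}\sup\mathbb E\|\widehat T-T\|_\infty$, where the supremum is over (A1) and (A2). Constants $c,C,C_1,\dots$, and those hidden in $\lesssim$, depend only on $(d,\beta,\lambda,L)$. Any further dependence is shown by a subscript.

We use two classical properties of expanding maps. Let $J=|\det DT|\in[1,L^d]$, and let

$$
\mathcal Lf(z)=\sum_{x\in T^{-1}(z)}\frac{f(x)}{J(x)}
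$$

be the transfer operator, so that $\int f\cdot(g\circ T)=\int(\mathcal Lf)\,g$.

**(E1)** Every point has the same number $b\le L^d$ of preimages, and they are at least $1/L$ apart. For any $z,z'$, the sets $T^{-1}(z)$ and $T^{-1}(z')$ can be matched so that matched points are at most $|z-z'|/\lambda$ apart.

Indeed, $T$ is a covering of degree $\int J$, and lifting a shortest path from $z$ to $z'$ gives the matching. A path between two distinct preimages of a point is mapped to a non-contractible loop, whose length is at least one.

**(E2)** There is an invariant probability measure $\mu$ with a density $\rho\ge c$ such that $\|\rho\|_{\rm Lip}\le C$ and

$$
\Big\|\mathcal L^kf-\rho\int f\Big\|_\infty\le C\theta^k\|f\|_{\rm Lip},\qquad k\ge0.
$$

Here $\theta<1$, and $\|\cdot\|_{\rm Lip}$ is the sum of the supremum norm and the Lipschitz constant. See Krzyżewski and Szlenk (1969), Liverani (1995) and Viana (1997). The cone argument in the last two references uses only $\lambda$, the Lipschitz constant of $\log J$ and the diameter of $\mathbb T$. The constants are therefore uniform over $\mathcal T$.

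## 3 A Structure-adaptive Dynamics Estimator (SADE)

For a trigonometric polynomial $g$ in one or several arguments from $\mathbb T$, let $g^\sharp$ be obtained by multiplying the Fourier coefficient at each frequency $m$ by $e^{2\pi^2\sigma^2|m|^2}$. Then

$$
\mathbb E\big[g^\sharp(Y_t,\dots,Y_{t+k-1})\,\big|\,X_t\big]=g(X_t,\dots,X_{t+k-1}). \tag{2}
$$

The usual deconvolution estimator localizes $X_t$ by a kernel of width $h$ in the single variable $Y_t$. Such a kernel has frequencies of order $1/h$, so (2) inflates it by a factor $\exp(c\sigma^2/h^2)$. This is the source of the logarithmic rates.

An oracle who knows $T$ can do much better. For the doubling map of the circle,

$$
\prod_{s=0}^{k-1}\cos^2\pi(T^sx-T^sz)=\frac{\sin^2\pi2^k(x-z)}{4^k\sin^2\pi(x-z)}.
$$

The right side is a kernel of width $2^{-k}$. The left side has degree one in each of the states $x,Tx,\dots,T^{k-1}x$. Localization occurs because each factor vanishes at the *wrong* preimage of $T^{s+1}z$. For linear maps, this is the product structure behind wavelet filters (Daubechies, 1988; Conze and Raugi, 1990). For an unknown nonlinear map, the positions of the zeros must be learned.

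We first construct the factors. Fix an even integer $p$ such that

$$
p\ge3(\beta+d+2),\qquad \lambda^{p/2}\ge4L^{2d}. \tag{3}
$$

**Lemma 1.** *Let $\eta\in(0,1/2)$. For every nonempty $(2L)^{-1}$-separated set $S\subset\mathbb T$, there are nonnegative trigonometric polynomials $G_S(\cdot,z)$, $z\in S$, of degree at most $C_\eta$, such that for all $x\in\mathbb T$*

$$
1-\eta\le\sum_{z\in S}G_S(x,z)\le1,\qquad G_S(x,z)\,|x-z|^p\le\lambda^{p/2}\operatorname{dist}(x,S)^p .
$$

Thus $G_S(x,\cdot)$ is a soft choice of the point of $S$ nearest to $x$. Appendix A gives an explicit formula.

One round of the procedure takes a pilot estimate $\widehat T$, a bandwidth $h$ and a block of times $I$. Put

$$
\varepsilon=h^{4/3},\qquad k=\lceil K_0\log(1/h)\rceil,
$$

where the constant $K_0$ is so large that $2^{-k}\le\varepsilon^p$ and $\theta^k\le h^{d+1}$. Let $\Gamma\ni0$ be a regular grid of $O(\varepsilon^{-d})$ points with covering radius at most $\varepsilon$. For $z'\in\Gamma$, the estimated preimage set $S(z')$ is a maximal $(2L)^{-1}$-separated subset of

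$$
\{z\in\Gamma:\ |\widehat T(z)-z'|\le(L+1)\varepsilon\}.
$$

We abbreviate $G_{z'}=G_{S(z')}$. A *chain* is a sequence $(z_0,\dots,z_k)$ with $z_k=0$ and $z_s\in S(z_{s+1})$ for $s<k$. The adjusted weight of a cube $Q$ is

$$
W_Q(x_0,\dots,x_{k-1})=\sum_{\text{chains}:\ z_0\in Q}\ \prod_{s=0}^{k-1}G_{z_{s+1}}(x_s,z_s). \tag{4}
$$

We use these weights in a local polynomial fit with debiased moments, in the spirit of Delaigle, Fan and Carroll (2009). The centres $a$ run over a regular grid of $O(h^{-d})$ points with covering radius at most $h$. Let $\mathcal Q(a)$ consist of the cubes of half-side $h/N$ centred at $a+hv$, where $v\in[-1,1]^d\cap N^{-1}\mathbb Z^d$ and $N=N(d,\beta)$ is a large integer. Define

$$
u_a(x)=\big(\sin2\pi(x^{(j)}-a^{(j)})\big)_{j\le d},\qquad e_l(x)=\exp(2\pi\mathrm i\,x^{(l)}).
$$

Let $\mathcal E_a$ be the family of functions of $(x_0,x_1)$ formed by $e_1(x_1),\dots,e_d(x_1)$ and the monomials in $u_a(x_0)$ of degree less than $\beta$. For $f$ in its span, put

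$$
\widehat M_Q(f)=\frac1{|I|}\sum_{t\in I}(W_Qf)^\sharp(Y_t,\dots,Y_{t+k-1}).
$$

Let $\widehat P_{a,l}$ minimize

$$
\max_{Q\in\mathcal Q(a)}\left|\frac{\widehat M_Q\big(e_l(x_1)-P(u_a(x_0))\big)}{\widehat M_Q(1)}\right| \tag{5}
$$

over complex polynomials $P$ of degree less than $\beta$ whose coefficients are bounded by a large constant $\Lambda$. The new estimate at $x$ has $l$-th coordinate $(2\pi)^{-1}\arg\widehat P_{a,l}(u_a(x))$, where $a$ is the centre nearest to $x$. If a step is undefined, the output is arbitrary.

**Algorithm 1 (SADE).** The inputs are $\eta$, a small constant $h_1$, and a final bandwidth $h_*\le h_1$.

1. Put $\ell=\lceil\log^2n\rceil$. Starting from the end of the record, choose blocks $I_0,I_1,\dots$ of $\lfloor n/\log n\rfloor$ consecutive times, with $\max I_0=n-\ell$ and $\max I_j=\min I_{j-1}-\ell$.
2. Let $F$ be the Fejér kernel on $\mathbb T$ of a large fixed order. For $a$ in a fixed fine grid, set the $l$-th coordinate of $\widehat T^{(0)}(a)$ to $(2\pi)^{-1}\arg\sum_{t\in I_0}F^\sharp(Y_t-a)\,e_l^\sharp(Y_{t+1})$. Extend to $\mathbb T$ by the nearest grid point.
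3. For $j=1,2,\dots$, obtain $\widehat T^{(j)}$ from one round with inputs $(\widehat T^{(j-1)},h_j,I_j)$. If $h_j=h_*$, return $\widehat T^{(j)}$. Otherwise put $h_{j+1}=\max(h_j^{5/4},h_*)$.

For $h_*\ge1/n$ there are $O(\log\log n)$ rounds. Each involves at most $C^k\le n^{O(1)}$ chains, the operation $\sharp$ acts on each factor of (4) separately, and (5) is a convex program of bounded size. The number of arithmetic operations is therefore polynomial in $n$.

## 4 Theoretical Properties of SADE

**Theorem 1.** *Assume (A1)–(A3). For every $\delta>0$ there is $A=A(\delta,d,\beta,\lambda,L)$ with the following property. For every $\sigma>0$ and $n\ge n_0(\sigma,\delta,d,\beta,\lambda,L)$, Algorithm 1, tuned as in Section 5.1, returns $\widehat T$ such that*

$$
\|\widehat T-T\|_\infty\le n^{-\beta/(2\beta+d+\delta+A\sigma^2)}
$$

*with probability at least $1-1/n$.*

For small fixed $\sigma$, the exponent is close to the optimal one for regression with error-free covariates (Stone, 1982). This does not conflict with the negative result of Lalley (1999). The estimator never recovers an individual state, and it uses only averages of signed weights.

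**Remark 1.** The proof applies (2) only to polynomials of bounded degree in each variable. It therefore gives a polynomial rate for any known i.i.d. noise whose Fourier coefficients do not vanish up to a fixed order.

The density $\rho$ is observed only through a Gaussian convolution, but it inherits a polynomial rate. So does the entropy $\int\log J\,d\mu$, which is the sum of the Lyapunov exponents.

**Corollary 1.** *Let $r_n$ be the bound of Theorem 1. With the same probability, $\rho$ can be estimated in the supremum norm, and the entropy in absolute value, with error at most $C\sqrt{r_n}\log(1/r_n)$.*

We turn to optimality. The condition in the next theorem says that $\mathcal T$ contains a neighbourhood of the map $x\mapsto3x$.

**Theorem 2.** *Let $\lambda<3<L$. For every $\sigma>0$ and all sufficiently large $n$,*

$$
R_n(\sigma)\ge c\Big(\frac{\sigma^2\log n}{n}\Big)^{\beta/(2\beta+d)}. \tag{6}
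$$

*If $\sigma\ge1$, then also, for all sufficiently large $n$,*

$$
R_n(\sigma)\ge n^{-4\beta/\sigma^2}. \tag{7}
$$

Since the loss is bounded, the two theorems give, for each $\sigma$ and large $n$,

$$
n^{-C/(1+\sigma^2)}\le R_n(\sigma)\le n^{-c/(1+\sigma^2)}.
$$

Moreover, the lower and upper limits of $-\log R_n(\sigma)/\log n$ as $n\to\infty$ both tend to $\beta/(2\beta+d)$ as $\sigma\to0$. By (7), the term $A\sigma^2$ in Theorem 1 has the correct order for large $\sigma$.

## 5 Proofs

### 5.1 Proof of Theorem 1

By (A2) and (E2), the law of $X_0$ is at most $C\mu$. We may therefore assume $X_0\sim\mu$, at the cost of a constant factor in the failure probability.

Consider one round with $h\le h_1$, where $h_1$ is a sufficiently small constant. Call the pilot *accurate* if $\|\widehat T-T\|_\infty\le\varepsilon=h^{4/3}$. Define

$$
w_Q(x)=W_Q(x,Tx,\dots,T^{k-1}x),\qquad M_Q(f)=\int w_Q(x)f(x,Tx)\,d\mu(x).
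$$

Let $2Q$ be the cube concentric with $Q$ and twice as wide. We first show that the weights localize the unobserved state.

**Lemma 2.** *There is a constant $C_1$ such that, if the pilot is accurate and $C_1\eta\le1$, then for every cube $Q$ of the round*

$$
M_Q(1)\ge c\,h^{d+C_1\eta},\qquad \int_{\mathbb T\setminus2Q}w_Q\,d\mu\le Ch^{\beta+1}M_Q(1).
$$

The main step is to bound the cost of debiasing.

**Lemma 3.** *There are constants $C_2\ge C_1$ and $C'_\eta$ such that the following holds with $\tau=C_2\eta+C'_\eta\sigma^2$. Fix an accurate pilot, and let $\Phi=(W_Qf)^\sharp$ with $Q\in\mathcal Q(a)$ and $f\in\mathcal E_a$. Then $\|\Phi\|_\infty\le C_{\eta,\sigma}h^{-\tau}$. Moreover,*

$$
\mathbb E\big[|\Phi(Y_t,\dots,Y_{t+k-1})|\,\big|\,X_t=x\big]\le\varphi(x)
$$

*for a function $\varphi$ with $\int\varphi\,d\mu\le C_{\eta,\sigma}h^{d-\tau}$ and $\|\varphi\|_{\rm Lip}\le C_{\eta,\sigma}^k$.*

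It is essential that $C_2$ does not depend on $\eta$. We now choose

$$
\eta=\min\Big(\frac14,\frac1{C_2},\frac{\delta}{8C_2}\Big),\qquad h_*=\Big(\frac{\log^6n}{n}\Big)^{1/(2\beta+d+4\tau)}. \tag{8}
$$

**Lemma 4.** *For $n\ge n_0$ and each round, the following holds outside an event of probability $n^{-2}$. If the pilot is accurate, then*

$$
|\widehat M_Q(f)-M_Q(f)|\le h^\beta M_Q(1)\quad\text{for all }a,\ Q\in\mathcal Q(a),\ f\in\mathcal E_a. \tag{9}
$$

*Also, $\|\widehat T^{(0)}-T\|_\infty\le h_1^{4/3}$ outside an event of probability $n^{-2}$.*

**Lemma 5.** *If the pilot is accurate and (9) holds, then the output of the round is within $Ch^\beta$ of $T$ in the supremum norm.*

Lemmas 2–5 are proved in Appendices B–E. We finish by induction, outside the exceptional events of Lemma 4. The first pilot is accurate. If the pilot of round $j$ is accurate, then, since $\beta\ge2$ and $h_1$ is small,

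$$
\|\widehat T^{(j)}-T\|_\infty\le Ch_j^\beta\le h_j^{5/3}\le h_{j+1}^{4/3}.
$$

So the next pilot is accurate as well, and the final error is at most $Ch_*^\beta$.

Put $A=4C'_\eta$. Then $4\tau\le\delta/2+A\sigma^2$, and for large $n$ the remaining $\delta/2$ absorbs the constant and the logarithm in (8). The total failure probability is $O(n^{-2}\log\log n)$, which is less than $1/n$ for large $n$. ∎

### 5.2 Proof of Corollary 1

Work on the event of Theorem 1. From a countable dense subset of $\mathcal T$, choose $\widetilde T$ with $\|\widetilde T-\widehat T\|_\infty\le2r_n$. The difference $\widetilde T-T$ lifts to a periodic function of size at most $3r_n$ with bounded second derivatives. Hence $\|D\widetilde T-DT\|_\infty\lesssim\sqrt{r_n}$.

By (E1), the preimages of any point under $T$ and $\widetilde T$ are matched within $3r_n$. This gives $\|(\widetilde{\mathcal L}-\mathcal L)\rho\|_\infty\lesssim\sqrt{r_n}$. By positivity and (E2), the powers of $\widetilde{\mathcal L}$ are uniformly bounded in the supremum norm. The identity

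$$
\widetilde{\mathcal L}^k\rho-\rho=\sum_{i<k}\widetilde{\mathcal L}^i(\widetilde{\mathcal L}-\mathcal L)\rho
$$

and (E2) now yield $\|\widetilde\rho-\rho\|_\infty\lesssim k\sqrt{r_n}+\theta^k$. Take $k=\lceil C\log(1/r_n)\rceil$. The estimators $\widetilde\rho$ and $\int\widetilde\rho\log\widetilde J$ have the stated accuracy. ∎

### 5.3 Proof of Theorem 2

Both bounds use maps conjugate to $x\mapsto3x$. Let $U_0$ be uniform on $\mathbb T$ and $U_t=3^tU_0$. For a smooth $v:\mathbb T\to\mathbb R^d$, let $P_v$ be the law of

$$
Y_t=U_t+v(U_t)+\sigma Z_t,\qquad 0\le t\le n.
$$

**Lemma 6.** *If $\|v\|_{C^\beta}$ and $\|v'\|_{C^\beta}$ are at most a small constant, then $P_v$ and $P_{v'}$ are instances of model (1) satisfying (A1) and (A2). Their maps obey $\|T_v-T_{v'}\|_\infty\ge\|v-v'\|_\infty$.*

*Proof.* The map $u\mapsto u+v(u)$ is a diffeomorphism close to the identity. Define $T_v$ by $T_v(u+v(u))=3u+v(3u)$. It is $C^\beta$-close to $x\mapsto3x$, and $X_0=U_0+v(U_0)$ has density at most $2$. This gives (A1) and (A2).

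Since $\|DT_{v'}-3I\|\le1$,

$$
|T_{v'}(u+v(u))-T_{v'}(u+v'(u))|\ge2|v(u)-v'(u)|.
$$

On the other hand,

$$
|T_v(u+v(u))-T_{v'}(u+v'(u))|=|v(3u)-v'(3u)|\le\|v-v'\|_\infty.
$$

Apply the triangle inequality at a point $u$ maximizing $|v-v'|$. ∎

To prove (6), take about $h^{-d}$ disjointly supported bumps $v_j$ of width $h$ and height $ch^\beta$. Revealing $U_0$ can only increase the Kullback–Leibler divergence, so

$$
\mathrm{KL}(P_{v_j},P_0)\le\frac{(n+1)\|v_j\|_2^2}{2\sigma^2}\lesssim\frac{nh^{2\beta+d}}{\sigma^2}.
$$

Let $h=(c\sigma^2\log n/n)^{1/(2\beta+d)}$ with $c$ small. For large $n$, the divergence is below one tenth of the logarithm of the number of bumps. Fano's method (Tsybakov, 2009, Theorem 2.5) and Lemma 6 give (6).

For (7) it suffices to treat $d=1$, because further coordinates can be left independent and unperturbed. Let $B:\mathbb R\to[0,1]$ be infinitely differentiable, compactly supported in $(1/3,2/3)$, with $B(1/2)=1$. Fix an even $K\ge4$ and $\alpha\in(0,1]$. For $u\in[0,1)$ write $r=3^{2K}u$ and $3^Kr=j+w$, with $j$ an integer and $w\in[0,1)$. Set

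$$
v(u)=\alpha(-1)^jB(r)B(w). \tag{10}
$$

Genovese et al. (2012) also compare an oscillation with its negative. In our setting the sign must stay hidden from the whole trajectory.

**Lemma 7.** *For $\sigma\ge1$ and $v$ given by (10), $\mathrm{TV}(P_v,P_{-v})\le C_\sigma\,n\,e^{-\sigma^2K}$.*

The proof is in Appendix F. We have $\|v\|_\infty=\alpha$ and $\|v\|_{C^\beta}\lesssim\alpha3^{3\beta K}$, so Lemma 6 applies with $\alpha=c\,3^{-3\beta K}$. Take the least admissible $K$ for which the bound of Lemma 7 is at most $1/2$. Then $K\le\sigma^{-2}\log n+C_\sigma$. Le Cam's two-point argument gives

$$
R_n(\sigma)\ge\alpha/2\ge c_\sigma\,n^{-3\beta\log3/\sigma^2}.
$$

Since $3\log3<4$, this proves (7). ∎

## Appendix A. Proof of Lemma 1

Let $s(x)=\pi^{-2}\sum_j\sin^2\pi x^{(j)}$. The ratio $|x|^2/s(x)$ extends to a positive continuous function on $\mathbb T$. Approximate it uniformly from above by a trigonometric polynomial and multiply by $s$. This gives a trigonometric polynomial $q$ with

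$$
|x|^2\le q(x)\le\lambda|x|^2.
$$

Put $H_z(x)=\prod_{z'\in S\setminus\{z\}}q(x-z')^{p/2}$ and $H=\sum_{z\in S}H_z$.

Separation implies $|S|\le C$. If $z^*\in S$ is nearest to $x$, every other point of $S$ is at least $1/(4L)$ from $x$. Hence $H(x)\ge H_{z^*}(x)\ge c$. Since also $\|H\|_{\rm Lip}\le C$, a Fejér mean of $1/H$ of order $C_\eta$ approximates $1/H$ with relative error at most $\eta/2$. Let $R$ be this mean multiplied by $1-\eta/2$, and define

$$
G_S(x,z)=R(x)H_z(x).
$$

These polynomials are nonnegative, and their sum $RH$ lies in $[1-\eta,1]$. For $z\ne z^*$,

$$
G_S(x,z)\le\frac{H_z(x)}{H_{z^*}(x)}=\Big(\frac{q(x-z^*)}{q(x-z)}\Big)^{p/2}\le\lambda^{p/2}\frac{|x-z^*|^p}{|x-z|^p}.
$$

For $z=z^*$ the required inequality follows from $G_S\le1$. ∎

## Appendix B. Proof of Lemma 2

Consider the set from which $S(z')$ is selected. It contains a point within $\varepsilon$ of each true preimage of $z'$. Each of its points $z$ has $|Tz-z'|\le(L+2)\varepsilon$, so by (E1) it lies within $(L+2)\varepsilon$ of a true preimage. The true preimages are $1/L$-separated and $\varepsilon$ is small. Hence $S(z')$ has exactly one point near each of them.

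Using (E1) again, we obtain for every $x'\in\mathbb T$ and $z'\in\Gamma$ a bijection between $T^{-1}(x')$ and $S(z')$ whose matched points $x,z$ satisfy

$$
|x-z|\le|x'-z'|/\lambda+(L+2)\varepsilon. \tag{11}
$$

Take $x'=Tx$ and apply Lemma 1, condition (3) and the inequality $(s+t)^p\le2s^p+C_pt^p$. For every $x\in\mathbb T$ and every $z\in S(z')$ this gives

$$
G_{z'}(x,z)\,|x-z|^p\le\frac{|Tx-z'|^p}{2L^{2d}}+C\varepsilon^p. \tag{12}
$$

Fix $x$ and put $x_s=T^sx$. Give each partial chain $(z_s,\dots,z_k)$ the weight $\prod_{i=s}^{k-1}G_{z_{i+1}}(x_i,z_i)$. By Lemma 1, the weights at level $s$ sum to a number in $[(1-\eta)^{k-s},1]$. Let $m_s$ be the weighted sum of $|x_s-z_s|^p$. Since $b\le L^d$, inequality (12) yields $m_s\le m_{s+1}/2+C\varepsilon^p$. Therefore

$$
m_0\lesssim2^{-k}+\varepsilon^p\lesssim\varepsilon^p.
$$

By Markov's inequality and (3), the chains with $|z_0-x|\ge h/(2N)$ have total weight at most

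$$
C(\varepsilon/h)^p=Ch^{p/3}\le Ch^{\beta+d+2}.
$$

This bounds $w_Q(x)$ for $x\notin2Q$.

All chains together have weight at least $(1-\eta)^k\ge h^{C_1\eta}\ge h$, where $C_1=4K_0$. Thus $w_Q\ge h^{C_1\eta}/2$ on the cube concentric with $Q$ and half as wide. Both claims follow by integration, using $\rho\ge c$. ∎

## Appendix C. Proof of Lemma 3

Write $f=f_0(x_0)f_1(x_1)$. For each chain, every factor of the corresponding term of $W_Qf$ is a trigonometric polynomial $g$ in one argument, of degree at most $C_\eta+\beta$, with $|g|\le1$. Bounding its Fourier coefficients by one gives

$$
\|g^\sharp-g\|_\infty\le\kappa,\qquad\|\mathbb Eg(\cdot+\sigma Z_0)-g\|_\infty\le\kappa,\qquad\kappa:=\eta+D_\eta(e^{D_\eta\sigma^2}-1),
$$

for some $D_\eta\ge1$. After debiasing, the two factors containing $f_0$ and $f_1$ are at most $1+\kappa\le C_{\eta,\sigma}\kappa$. Hence

$$
|\Phi(y)|\le C_{\eta,\sigma}\sum_{\text{chains}:\ z_0\in Q}\ \prod_{s<k}\big(G_{z_{s+1}}(y_s,z_s)+\kappa\big)\le C_{\eta,\sigma}(1+b\kappa)^k. \tag{13}
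$$

By independence of the noise variables, we may take

$$
\varphi(x)=C_{\eta,\sigma}\sum_{\text{chains}:\ z_0\in Q}\ \prod_{s<k}\big(G_{z_{s+1}}(T^sx,z_s)+2\kappa\big).
$$

There are $b^k$ chains and $T^s$ is $L^k$-Lipschitz, so $\|\varphi\|_{\rm Lip}\le C_{\eta,\sigma}^k$. It remains to bound $\int\varphi$.

**A one-step inequality.** We claim that there is a function $V(e)=1+A_1e+A_2e^p$, with $A_1,A_2$ independent of $\eta$ and $\sigma$, such that for all $x'\in\mathbb T$, $z'\in\Gamma$ and $z\in S(z')$,

$$
\sum_{x\in T^{-1}(x')}\frac{J(z)}{J(x)}\big(G_{z'}(x,z)+2\kappa\big)V(|x-z|)\le\big(1+C(\kappa+\varepsilon)\big)V(|x'-z'|). \tag{14}
$$

Put $e=|x'-z'|$, and let $x^*$ be the preimage of $x'$ matched with $z$ in (11). Let $L_J\le C$ bound the Lipschitz constant of $J$, and choose $A_1$ with $(A_1+L_J)/\lambda\le A_1-1$. We split the left side of (14) into four parts.

1. The terms containing $\kappa$ sum to at most $2\kappa L^{2d}V(\sqrt d)$.

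2. By (12), the terms containing $G_{z'}(x,z)A_2|x-z|^p$ sum to at most $A_2e^p/2+CA_2\varepsilon$.

3. By (11) and $J\ge1$, the remaining term at $x^*$ is at most
$$
(1+L_J|x^*-z|)(1+A_1|x^*-z|)\le1+(A_1-1)e+A_1L_Je^2+C\varepsilon .
$$
Here $A_1L_Je^2\le e+(A_1L_J)^{p-1}e^p$.

4. Let $x\ne x^*$. If $e\le1/(4L)$, then $|x-z|\ge1/(2L)$ by (E1) and (11), and (12) gives $G_{z'}(x,z)\le C(e^p+\varepsilon)$. If $e>1/(4L)$, the same bound follows from $G_{z'}\le1$. So the remaining terms with $x\ne x^*$ sum to at most $C(e^p+\varepsilon)$, with $C$ independent of $A_2$.

Choose $A_2$ so that $A_2/2$ exceeds the sum of the coefficients of $e^p$ in parts 3 and 4. The total is then at most $V(e)+C(\kappa+\varepsilon)$. Since $V\ge1$, this proves (14).

**Summation over chains.** Fix a chain and insert the factor $V(|x-z_0|)\ge1$ into its integral. Apply $\int f\cdot(g\circ T)=\int(\mathcal Lf)g$ and (14) alternately, $k$ times. This gives

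$$
\int\prod_{s<k}\big(G_{z_{s+1}}(T^sx,z_s)+2\kappa\big)\,dx\le C\big(1+C(\kappa+\varepsilon)\big)^k\prod_{s<k}\frac1{J(z_s)}.
$$

Starting from $\bar z_k=0$, the bijections (11) assign to each chain a true backward orbit $(\bar z_0,\dots,\bar z_k)$ with $|\bar z_s-z_s|\le C\varepsilon$. Distinct chains give distinct points $\bar z_0\in T^{-k}(0)$, and $z_0\in Q$ implies $\bar z_0\in2Q$. Hence

$$
\sum_{\text{chains}:\ z_0\in Q}\ \prod_{s<k}\frac1{J(z_s)}\le(1+C\varepsilon)^k\,\mathcal L^k\mathbf 1_{2Q}(0)\lesssim h^d+\frac{\theta^k}{h}\lesssim h^d .
$$

Here we used $k\varepsilon\le C$, and applied (E2) to a majorant of $\mathbf 1_{2Q}$ with integral $O(h^d)$ and Lipschitz norm $O(1/h)$. Thus $\int\varphi\,d\mu\le C_{\eta,\sigma}h^d(1+C\kappa)^k$.

Finally, Bernoulli's inequality gives $1+C\kappa\le\exp(C\eta+CD_\eta^2\sigma^2)$. Since $k\le2K_0\log(1/h)$, both $(1+C\kappa)^k$ and the factor $(1+b\kappa)^k$ in (13) are at most $h^{-\tau}$, with $\tau$ of the stated form. ∎

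## Appendix D. Proof of Lemma 4

Let $\mathcal F_t$ be generated by $X_t,Z_t,Z_{t+1},\dots$. These $\sigma$-fields decrease with $t$. Earlier rounds use later blocks, so the pilot is $\mathcal F_{t+\ell}$-measurable for every $t$ in the current block $I$. We work on the event that it is accurate.

By stationarity and (E2), every Lipschitz function $g$ satisfies

$$
\mathbb E[g(X_t)\mid\mathcal F_{t+\ell}]=\frac{\mathcal L^\ell(\rho g)}{\rho}(X_{t+\ell})=\int g\,d\mu+O(\theta^\ell\|g\|_{\rm Lip}). \tag{15}
$$

This remains true when $g$ is $\mathcal F_{t+\ell}$-measurable.

Put $\xi_t=\Phi(Y_t,\dots,Y_{t+k-1})$. Apply (15) to $g(x)=w_Q(x)f(x,Tx)$ and to $g=\varphi$. Both have Lipschitz norm at most $C_{\eta,\sigma}^k$, with $k\lesssim\log n$, while $\ell\ge\log^2n$. By (2) and Lemma 3, for large $n$,

$$
\big|\mathbb E[\xi_t\mid\mathcal F_{t+\ell}]-M_Q(f)\big|\le\frac1n,\qquad\mathbb E[|\xi_t|^2\mid\mathcal F_{t+\ell}]\le C_{\eta,\sigma}h^{d-2\tau},\qquad|\xi_t|\le C_{\eta,\sigma}h^{-\tau}.
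$$

Within each residue class modulo $\ell$, read backwards in time, the variables $\xi_t-\mathbb E[\xi_t\mid\mathcal F_{t+\ell}]$ are martingale differences. We use the inequality of Freedman (1975): a sum of $m$ real martingale differences, bounded by $M$ and with conditional variances at most $v$, exceeds $C(\sqrt{mvx}+Mx)$ in modulus with probability at most $2e^{-x}$.

Take $x=\log^2n$. A union bound covers the real and imaginary parts, the residue classes and the polynomially many pairs $(Q,f)$. Outside an event of probability $n^{-2}$,

$$
|\widehat M_Q(f)-M_Q(f)|\le C_{\eta,\sigma}\left(\sqrt{\frac{h^{d-2\tau}\log^5n}{n}}+\frac{h^{-\tau}\log^5n}{n}\right).
$$

For $h\ge h_*$, the right side is at most $C_{\eta,\sigma}h^{\beta+d+\tau}/\sqrt{\log n}$. Lemma 2 gives $M_Q(1)\ge ch^{d+\tau}$, so (9) holds for large $n$.

For the initial estimate, the summands have mean $\int F(x-a)e_l(Tx)\rho(x)\,dx$. As the order of $F$ grows, this tends to $\rho(a)e_l(Ta)$, uniformly in $a$ and $T$. For a fixed order, the argument above shows that the empirical averages are within $o(1)$ of their means, outside an event of probability $n^{-2}$. Since $\rho\ge c$ and $T$ is $L$-Lipschitz, a sufficiently large order and a sufficiently fine grid give accuracy $h_1^{4/3}$. ∎

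## Appendix E. Proof of Lemma 5

Fix $a$ and $l$. The map $u_a$ is a smooth coordinate system near $a$. Let $P^*$ be the Taylor polynomial of degree $\beta-1$ of $e_l\circ T$ in these coordinates. Its coefficients are bounded by a constant, which we take as $\Lambda$, and

$$
|e_l(Tx)-P^*(u_a(x))|\le C|x-a|^\beta,\qquad x\in\mathbb T. \tag{16}
$$

Let $\nu_Q$ be the probability measure $w_Q\,d\mu/M_Q(1)$. By (9), for every admissible $P$, the ratio in (5) is within $Ch^\beta$ of $\int(e_l\circ T-P\circ u_a)\,d\nu_Q$. By (16) and Lemma 2, the criterion at $P^*$ is at most $Ch^\beta$. The same then holds at the minimizer. Thus $\Delta=\widehat P_{a,l}-P^*$ satisfies

$$
\Big|\int\Delta(u_a(x))\,d\nu_Q(x)\Big|\le Ch^\beta,\qquad Q\in\mathcal Q(a). \tag{17}
$$

Let $\|\Delta\|$ be the maximum of $|\Delta|$ on $[-2\pi h,2\pi h]^d$, attained at $u^*$. By equivalence of norms on polynomials, $\Delta$ has Lipschitz constant at most $C_{d,\beta}\|\Delta\|/h$ on $[-6\pi h,6\pi h]^d$.

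Choose $Q\in\mathcal Q(a)$ with centre $a+hv$ such that $|2\pi hv-u^*|_\infty\le2\pi h/N$. For $x\in2Q$,

$$
|u_a(x)-u^*|_\infty\le6\pi h/N+Ch^3\le7\pi h/N.
$$

If $N$ is large enough in terms of $d$ and $\beta$, then $|\Delta(u_a(x))-\Delta(u^*)|\le\|\Delta\|/4$ on $2Q$. Outside $2Q$ we have $|\Delta\circ u_a|\le C$, and $\nu_Q(\mathbb T\setminus2Q)\le Ch^{\beta+1}$ by Lemma 2. The left side of (17) is therefore at least $\|\Delta\|/2-Ch^{\beta+1}$, so $\|\Delta\|\le Ch^\beta$.

Together with (16), this gives $|\widehat P_{a,l}(u_a(x))-e_l(Tx)|\le Ch^\beta$ whenever $|x-a|\le h$. Since $|e_l|=1$, the arguments differ by at most $Ch^\beta$ modulo $2\pi$. ∎

## Appendix F. Proof of Lemma 7

Pass from $P_{-v}$ to $P_v$ by changing the sign of the perturbation at one time after another. It suffices to show that the change at time $t$ costs at most $C_\sigma e^{-\sigma^2K}$ in total variation.

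This cost can only grow if we give the observer more information. Extend the record to time $n+3K$. Write $U_0=\sum_{i\ge0}\omega_i3^{-i-1}$, and reveal all ternary digits except $\omega_{t+2K},\dots,\omega_{t+3K-1}$. Then $w=U_{t+3K}$ is known, and

$$
U_{t+2K}=r_j:=(j+w)/3^K,
$$

where $j$ is uniform on $\{0,\dots,3^K-1\}$. The two conditional laws coincide unless $\omega_t=\dots=\omega_{t+2K-1}=0$ and $B(w)\ne0$, so we assume both. Only the values of $j$ with $B(r_j)\ne0$ contribute to their difference, and for these $v(U_t)\ne0$.

**The difference of the densities.** If $v(U_s)\ne0$, then $\omega_s=\dots=\omega_{s+2K-1}=0$ and $\omega_{s+2K}=\omega_{s+3K}=1$. Two such times must be more than $3K$ apart. For the contributing values of $j$, we thus have $v(U_s)=0$ whenever $0<|s-t|\le3K$. The means of the observations at times $s\ne t$ are as follows.

- For $s\ge t+3K$, the mean does not depend on $j$.
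- For $s=t+2K+i$ with $0\le i<K$, it equals $3^ir_j$.
- For $s<t+2K$, it equals $g_s(r_j)$, where $g_s$ is a smooth function determined by the revealed digits.

In the last case, $U_s$ is affine in $r_j$ with slope $3^{s-t-2K}$. The term $v(U_s)$ can be nonzero only if $s<t-3K$. It is then either identically zero or equal to $\pm\alpha B(U_{s+2K})B(U_{s+3K})$, with a revealed sign and with arguments of slope at most $3^{s-t+K}$. Summing geometric series gives $\sum_s\|g_s^{(q)}\|_\infty\le C_q$ for every $q\ge1$.

Let $\phi$ be the density of $\sigma Z_0$ modulo one, and put $\alpha(r)=\alpha B(r)B(w)$. Define a function of $(y_s)_{s<t+2K}$ by

$$
\Theta(r)=\Big[\phi\big(y_t-3^{-2K}r-\alpha(r)\big)-\phi\big(y_t-3^{-2K}r+\alpha(r)\big)\Big]\prod_{s<t+2K,\ s\ne t}\phi\big(y_s-g_s(r)\big).
$$

It vanishes for $r$ near $0$ and $1$. Each undifferentiated factor of the product has $L^1$ norm one, so Leibniz's rule gives $\sup_r\|\Theta^{(q)}(r)\|_{L^1}\le C_q$, uniformly in $t$ and $K$. Up to the common density of the later observations, the difference of the conditional densities is

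$$
\Xi=3^{-K}\sum_{j}(-1)^j\,\Theta(r_j)\prod_{i<K}\phi\big(y_{t+2K+i}-3^ir_j\big).
$$

**Fourier expansion.** With $N_K=(3^K-1)/2$ we have

$$
(-1)^j=e^{-\pi\mathrm iw}\,e^{\pi\mathrm ir_j}\,e^{2\pi\mathrm iN_Kr_j}.
$$

Expand $e^{\pi\mathrm ir}\Theta(r)=\sum_l\Theta_le^{2\pi\mathrm ilr}$ on $[0,1]$. The derivative bounds give $\|\Theta_l\|_{L^1}\le C_q(1+|l|)^{-q}$ for every $q$. Expand also

$$
\phi(y-x)=\sum_{m\in\mathbb Z}e^{-2\pi^2\sigma^2m^2}e^{2\pi\mathrm im(x-y)}.
$$

Averaging over $j$ removes every frequency in $r_j$ that is not divisible by $3^K$. In the last $K$ variables, bound the $L^1$ norm by the $L^2$ norm and use Parseval's identity. We obtain

$$
\|\Xi\|_{L^1}\le\sum_l\|\Theta_l\|_{L^1}\Big(\sum_{m\in\mathcal M_l}e^{-4\pi^2\sigma^2|m|^2}\Big)^{1/2}, \tag{18}
$$

where $\mathcal M_l=\{m\in\mathbb Z^K:\ l+N_K+\sum_{s<K}m_s3^s\equiv0\pmod{3^K}\}$.

Suppose first that $|l|\le3^{K/2}/2$, and let $m\in\mathcal M_l$. Divide the congruence by $3^i$, where $K/2<i\le K$. Since $N_K/3^i\equiv\frac12-\frac12\,3^{-i}\pmod1$,

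$$
\Big|\sum_{s<i}m_s3^{s-i}\Big|\ge\frac12-\frac{|l|+1/2}{3^i}\ge\frac14 .
$$

By Young's convolution inequality, the squares of the left sides sum over $i$ to at most $|m|^2/4$. Hence $|m|^2\ge K/8$. For $\sigma\ge1$, the inner sum in (18) is then at most

$$
e^{-\pi^2\sigma^2K/4}\Big(\sum_{a\in\mathbb Z}e^{-2\pi^2a^2}\Big)^K\le e^{-2\sigma^2K}.
$$

These values of $l$ contribute at most $Ce^{-\sigma^2K}$ to (18).

For the remaining $l$, the inner sum is at most $2^K$. Their contribution is at most $C_q\,2^{K/2}3^{-K(q-1)/2}$. For $q$ large in terms of $\sigma$, this is at most $C_\sigma e^{-\sigma^2K}$. Summing over $t=0,\dots,n$ completes the proof. ∎

## References

T. Adams and A. Nobel. Finitary reconstruction of a measure preserving transformation. *Israel J. Math.*, 126, 2001.

D. Bosq and D. Guégan. Nonparametric estimation of the chaotic function and the invariant measure of a dynamical system. *Statist. Probab. Lett.*, 25, 1995.

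J. Capitao-Miniconi, É. Gassiat and L. Lehéricy. Support and distribution inference from noisy data. arXiv:2304.09452, 2023.

F. Comte, C. Lacour and Y. Rozenholc. Adaptive estimation of the dynamics of a discrete time stochastic volatility model. *J. Econometrics*, 154, 2010.

J.-P. Conze and A. Raugi. Fonctions harmoniques pour un opérateur de transition et applications. *Bull. Soc. Math. France*, 118, 1990.

I. Daubechies. Orthonormal bases of compactly supported wavelets. *Comm. Pure Appl. Math.*, 41, 1988.

A. Delaigle, J. Fan and R. Carroll. A design-adaptive local polynomial estimator for the errors-in-variables problem. *J. Amer. Statist. Assoc.*, 104, 2009.

J. Fan and Y. Truong. Nonparametric regression with errors in variables. *Ann. Statist.*, 21, 1993.

D. Freedman. On tail probabilities for martingales. *Ann. Probab.*, 3, 1975.

C. Genovese, M. Perone-Pacifico, I. Verdinelli and L. Wasserman. Manifold estimation and singular deconvolution under Hausdorff loss. *Ann. Statist.*, 40, 2012.

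S. Hammel. A noise reduction method for chaotic systems. *Phys. Lett. A*, 148, 1990.

M. Hristache, A. Juditsky, J. Polzehl and V. Spokoiny. Structure adaptive approach for dimension reduction. *Ann. Statist.*, 29, 2001.

E. Kostelich and J. Yorke. Noise reduction in dynamical systems. *Phys. Rev. A*, 38, 1988.

K. Krzyżewski and W. Szlenk. On invariant measures for expanding differentiable mappings. *Studia Math.*, 33, 1969.

S. Lalley. Beneath the noise, chaos. *Ann. Statist.*, 27, 1999.

S. Lalley and A. Nobel. Denoising deterministic time series. *Dyn. Partial Differ. Equ.*, 3, 2006.

C. Liverani. Decay of correlations. *Ann. of Math.*, 142, 1995.

K. McGoff, S. Mukherjee, A. Nobel and N. Pillai. Consistency of maximum likelihood estimation for some dynamical systems. *Ann. Statist.*, 43, 2015.

K. McGoff, S. Mukherjee and N. Pillai. Statistical inference for dynamical systems: a review. *Statist. Surveys*, 9, 2015.

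N. Puchkin and V. Spokoiny. Structure-adaptive manifold estimation. arXiv:1906.05014, 2019.

I. Steinwart and M. Anghel. Consistency of support vector machines for forecasting the evolution of an unknown ergodic dynamical system from observations with unknown noise. *Ann. Statist.*, 37, 2009.

C. Stone. Optimal global rates of convergence for nonparametric regression. *Ann. Statist.*, 10, 1982.

A. Tsybakov. *Introduction to Nonparametric Estimation*. Springer, 2009.

M. Viana. *Stochastic Dynamics of Deterministic Systems*. IMPA, 1997.
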